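\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mo}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Zero-cycles on cubic threefolds over $p$-adic fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{flushleft}\textbf{Abstract.} We show that over every $p$-adic field there are smooth cubic threefolds whose Chow group of zero-cycles of degree zero does not vanish. This answers in the negative a question recorded by Esnault and Wittenberg. For odd $p$ we give explicit examples where the group is $\Z/2$. We also obtain non-vanishing for intersections of two quadrics in $\p^5$ and for hypersurfaces of degree $d$ in almost $d^2$ variables.
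\end{flushleft}

\section{Introduction.}
Let $k$ be a $p$-adic field and let $X\subset\p^n_k$ be a smooth cubic hypersurface. Let $\CH_0(X)$ be the group of zero-cycles on $X$ modulo rational equivalence, and let $A_0(X)$ be its subgroup of degree zero. Write $X(k)/R$ for the set of rational points modulo $R$-equivalence, the relation generated by morphisms $\p^1_k\to X$.

For a cubic surface $A_0(X)$ may be non-zero, and it is then detected by the Brauer group (see \cite{ct83}). In dimension at least $3$ one has $\Br(X)=\Br(k)$ (Appendix A in \cite{pv}), so that this source of invariants disappears. Madore proved that $A_0(X)=0$ if $X$ has good reduction and $p\geq5$ (see \cite{mad1}), and also if $n\geq 11$ (see \cite{mad2}). In the second paper he found a smooth cubic threefold with $A_0\neq0$ over $\mathbb{C}((a))((b))$. Colliot-Th\'el\`ene asked about a $p$-adic analogue (Section 12.6.2 in \cite{ct11}). Esnault and Wittenberg showed in \cite{ew} that the natural diagonal candidate has $A_0=0$. They left open the question whether $A_0(X)$ vanishes for every smooth cubic hypersurface of dimension at least $3$ over a $p$-adic field.

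We show that it does not. Counterexamples of dimension $3$ exist over every non-archimedean local field, and they are cut out by a congruence condition on the equation (Theorem \ref{main}). Over $\Q_p$ we have for instance the following.

\begin{thm}[Corollary \ref{explicit}]\label{intro}
Let $p$ be an odd prime and let $u$ be an integer which is not a square modulo $p$. The cubic threefold $X\subset\p^4_{\Q_p}$ with equation
\begin{multline*}
x_0(x_1^2-ux_2^2+px_3^2-pux_4^2-p^2x_0^2)\\
+p^2(x_1^2x_3+x_3^2x_2+x_2^2x_4+x_4^2x_1)=0
\end{multline*}
is smooth, and $A_0(X)\cong\Z/2$. The non-zero class is the difference of the points $(1:p:0:0:0)$ and $(0:1:0:0:0)$.
\end{thm}

In particular these two points are not $R$-equivalent, and their difference lies in the kernel of the \'etale cycle class map. It also follows that over a fixed number field there is no bound for the size of $A_0$, or for the number of $R$-equivalence classes, of smooth cubic threefolds. The closest earlier examples we know are due to Parimala and Suresh \cite{ps}. They found quadric fibrations over $p$-adic curves carrying zero-cycles which the Brauer group does not see.

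The method is not special to cubics. It gives smooth intersections of two quadrics in $\p^5$ with $A_0\neq0$. When $d$ is a power of $2$ it gives smooth hypersurfaces of degree $d$ in $\p^{d^2-3}$ with $A_0\neq 0$. Triviality of $A_0$ over fields of dimension two is considered in Section 12.6 of \cite{ct11} as a test for higher rational connectedness, whose usual numerical range is $n\geq d^2$. Our examples come within $3$ of that range.

The model for the argument is a real cubic with an oval. On a real variety the parity of the degree of a zero-cycle on one connected component is invariant under rational equivalence (see \cite{cti}). Over $k$ there is an anisotropic quadratic form in four variables, hence a nodal cubic threefold whose node is an isolated rational point. After a small smoothing the rational points fall into a cluster near the old node and a part far from it. We prove that the parity of the degree near the node is again an invariant. Since $X(k)$ is totally disconnected, the topological argument has to be replaced. We read this degree off from the Chow form of the zero-cycle, by means of a valuation with an irrational weight. Weil reciprocity then moves the computation to points lying between the two parts, and at such points the quadratic form forces every contribution to be even. The invariant is related to the specialization maps used in \cite{mad2} and \cite{ew}, but no regular model is needed.

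Section 2 contains the definitions and an estimate for anisotropic forms. In Section 3 we construct the invariants. Section 4 applies them to cubic threefolds. In Section 5 we compute $A_0$ exactly for a family of examples with $p$ odd. Section 6 deals with other complete intersections.

\section{Valuations and gaps.}
From now on $k$ is a non-archimedean local field of any characteristic, with ring of integers $\mo$, uniformizer $\pi$ and residue field $\F_q$. Its valuation $v$ is normalized by $v(\pi)=1$.

\emph{Notations.}

(1) A \emph{valued field over $k$} is an extension $L$ of $k$ with a valuation $w:L^*\to\mathbb{R}$ extending $v$. Its value group is $\Gamma_L$ and its residue field is $\kappa_L$. An algebraic extension of $k$ is a valued field over $k$ in a unique way.

(2) For a vector $y=(y_1,\dots,y_r)$ with entries in $L$ we put $w(y)=\min_i w(y_i)$.

(3) For $x=(x_0:\dots:x_n)\in\p^n(L)$ we put
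\[\mu(x)=w(x_1,\dots,x_n)-w(x_0)\in\mathbb{R}\cup\{\pm\infty\}.\]
For a closed point $P$ of $\p^n_k$ we compute $\mu(P)$ in $k(P)$. It lies in $\Q\cup\{\pm\infty\}$.

(4) We fix an irrational number $\theta>0$. A closed point $P$ is \emph{inner} if $\mu(P)>\theta$ and \emph{outer} if $\mu(P)<\theta$. For a zero-cycle $z=\sum n_PP$ we put
\[\deg^+(z)=\sum_{P\text{ inner}}n_P\,[k(P):k].\]

\begin{defn}
Let $m$ be a positive integer. A valued field $L$ over $k$ is \textbf{$m$-admissible} if, for every prime $\ell$ dividing $m$, the field $\kappa_L$ does not contain $\F_{q^\ell}$ and the group $\Gamma_L$ does not contain $1/\ell$.
\end{defn}

\begin{rem}\label{odd}
The condition depends only on the primes dividing $m$. A finite extension of $k$ of degree prime to $m$ is $m$-admissible.
\end{rem}

\begin{defn}
A closed subscheme $X\subset\p^n_k$ has an \textbf{$m$-gap} if $\mu(x)\neq\theta$ for every $m$-admissible valued field $L$ and every $x\in X(L)$.
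\end{defn}

Gaps will come from the classical anisotropic forms of degree $m$ in $m^2$ variables. Let $N_m$ be the norm form of the unramified extension of $k$ of degree $m$, written in an $\mo$-basis of its ring of integers. We take $N_1(y)=y$. Define
\[\nu_m(y)=\sum_{j=0}^{m-1}\pi^jN_m(y^{(j)}),\]
where $y=(y^{(0)},\dots,y^{(m-1)})$ consists of $m$ blocks of $m$ variables.

\begin{lemma}\label{form}
If $L$ is $m$-admissible and $0\neq y\in L^{m^2}$, then the non-zero terms $\pi^jN_m(y^{(j)})$ have pairwise distinct valuations $j+m\,w(y^{(j)})$. In particular
\[w(\nu_m(y))\leq m\,w(y)+m-1.\]
\end{lemma}
\begin{proof}
The field $\kappa_L$ contains no subfield of $\F_{q^m}$ larger than $\F_q$. So $\F_{q^m}\otimes_{\F_q}\kappa_L$ is a field, and the reduction of $N_m$ is anisotropic over $\kappa_L$. This gives $w(N_m(y^{(j)}))=m\,w(y^{(j)})$. If the terms with indices $j\neq j'$ had the same finite valuation, then $\Gamma_L$ would contain $(j-j')/m$. As it contains $\Z$, it would contain $1/\ell$ for some prime $\ell$ dividing $m$, which is excluded. The valuation of the sum is therefore the least valuation of its terms.
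\end{proof}

\section{Two invariants attached to a gap.}
We begin with $R$-equivalence, where the intermediate value theorem is enough.

\begin{prop}\label{req}
If $X\subset\p^n_k$ has an $m$-gap for some $m$, then no inner $k$-point of $X$ is $R$-equivalent to an outer one.
\end{prop}
\begin{proof}
Otherwise there is a morphism $f:\p^1_k\to X$ with $f(0)$ inner and $f(\infty)$ outer. Write $f=(f_0:\dots:f_n)$ with coprime polynomials $f_i\in k[t]$. Then $f_0\neq0$ and $(f_1,\dots,f_n)\neq0$. For $s\in\mathbb{R}$ let $w_s$ be the valuation of $k(t)$ given by
\[w_s\Big(\sum a_jt^j\Big)=\min_j\,(v(a_j)+js).\]
The function $\mu_s=w_s(f_1,\dots,f_n)-w_s(f_0)$ is continuous in $s$, and it is piecewise of the form $a+bs$ with $a,b\in\Z$. It tends to $\mu(f(0))$ as $s\to+\infty$ and to $\mu(f(\infty))$ as $s\to-\infty$. So $\mu_s=\theta$ for some $s$, and this $s$ is irrational. Then $(k(t),w_s)$ has value group $\Z\oplus\Z s$ and residue field $\F_q$. It is $m$-admissible, and $f\in X(k(t))$ contradicts the gap.
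\end{proof}

For rational equivalence we need an auxiliary field. Let $K=k(T_0,\dots,T_n)$, with the valuation
\[w\Big(\sum_I a_IT_0^{i_0}\cdots T_n^{i_n}\Big)=\min_I\,(v(a_I)+i_0\theta).\]
Then $\Gamma_K=\Z\oplus\Z\theta$, and $\kappa_K=\F_q(\overline T_1,\dots,\overline T_n)$ is a rational function field in $n$ variables. The henselization $K^h$ has the same value group and residue field. Define
\[b:\Q\oplus\Q\theta\to\Q,\qquad b(\alpha+\beta\theta)=\beta.\]

\begin{lemma}\label{generic}
Let $(L,w)$ be a valued field extending $(K,w)$. Let $x_1,\dots,x_n$ lie in a subfield of $L$ which contains $k$ and whose residue field is algebraic over $\F_q$. Then $w(T_1x_1+\dots+T_nx_n)=w(x_1,\dots,x_n)$.
\end{lemma}
\begin{proof}
We may assume that $w(x_1,\dots,x_n)=0$. The $\overline T_i$ are algebraically independent over $\F_q$, so they are linearly independent over every algebraic extension of $\F_q$ inside $\kappa_L$. Thus $\sum\overline T_i\overline x_i\neq0$.
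\end{proof}

\begin{lemma}\label{norm}
Let $\ell$ be a prime and let $L$ be a finite extension of $K^h$ which is not $\ell$-admissible. Then $b(w(N_{L/K^h}a))\in\ell\Z$ for all $a\in L^*$.
\end{lemma}
\begin{proof}
The group $\Gamma_L$ contains $\Z\oplus\Z\theta$ with finite index $e$. Write $\Gamma_L\cap\Q=\frac1{e_1}\Z$ and $b(\Gamma_L)=\frac1{e_2}\Z$, so that $e=e_1e_2$. Let $f=[\kappa_L:\kappa_K]$. By Ostrowski's lemma on finite extensions of henselian fields, $ef$ divides $[L:K^h]$. Therefore
\[b(w(N_{L/K^h}a))=[L:K^h]\cdot b(w(a))\in e_1f\,\Z.\]
If $1/\ell\in\Gamma_L$, then $\ell$ divides $e_1$. If $\F_{q^\ell}\subset\kappa_L$, then $\kappa_L$ contains the extension $\F_{q^\ell}(\overline T_1,\dots,\overline T_n)$ of $\kappa_K$, and $\ell$ divides $f$.
\end{proof}

\begin{thm}\label{inv}
Let $\ell$ be a prime and assume that $X\subset\p^n_k$ has an $\ell$-gap. Then $z\mapsto\deg^+(z)\bmod\ell$ induces a homomorphism
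\[\varphi:\CH_0(X)\to\Z/\ell.\]
\end{thm}
\begin{proof}
Let $C$ be a normal integral projective curve over $k$, let $g:C\to X$ be a finite morphism, and let $h\in k(C)^*$ have divisor $\sum n_PP\neq0$. We must show that $\ell$ divides $\deg^+(g_*\operatorname{div}h)$.

Choose a linear form $\lambda$ over $k$ which does not vanish at $g(P)$ for any $P$ with $n_P\neq0$. Divide the homogeneous coordinates by $\lambda$ and pull them back to $C$. This gives functions $x_0,\dots,x_n\in k(C)$. On the regular integral curve $C_K$ consider
\[f=T_0x_0+T_1x_1+\dots+T_nx_n.\]
Its divisor is $Z-(\operatorname{div}g^*\lambda)_K$, where $Z=\sum m_QQ$ is the pull-back of the generic hyperplane. The generic hyperplane contains no point which is algebraic over $k$. So every point $Q$ of $Z$ lies over the generic point of $C$, and $K(Q)$ contains $k(C)$. In particular $f$ and $h$ have divisors with disjoint supports. Weil reciprocity gives
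\begin{equation}\label{weil}
\prod_P N_{K(P)/K}\big(f(P)\big)^{n_P}=c\prod_Q N_{K(Q)/K}\big(h(Q)\big)^{m_Q},
\end{equation}
where $K(P)=k(P)\otimes_kK$, and where $c\in k^*$ accounts for $\operatorname{div}g^*\lambda$. (The law holds on regular projective curves in any characteristic, since the norm along $h:C_K\to\p^1_K$ reduces it to $\p^1_K$.) We apply $b\circ w$ to both sides of (\ref{weil}). The constant $c$ contributes $0$.

\emph{The left side.} Extend $w$ to $\overline k(T_0,\dots,T_n)$. The norm of $f(P)$ is a product of $[k(P):k]$ factors $T_0a_0+\dots+T_na_n$, where $(a_0,\dots,a_n)$ is a conjugate of $(x_0(P),\dots,x_n(P))$. By Lemma \ref{generic} the sum of the last $n$ terms has valuation $w(a_1,\dots,a_n)\in\Q\cup\{\infty\}$. The first term has valuation $\theta+w(a_0)$, which is irrational or infinite. The two values are not both infinite, so they differ, and the valuation of the factor is their minimum. Its image under $b$ is $1$ if $g(P)$ is inner and $0$ if $g(P)$ is outer. Thus the left side gives $\deg^+(g_*\operatorname{div}h)$.

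\emph{The right side.} Fix $Q$. The algebra $K(Q)\otimes_KK^h$ is a product of finite field extensions $L$ of $K^h$, and the norm of $h(Q)$ is the product of the norms $N_{L/K^h}(h)$. We show that $b(w(N_{L/K^h}h))\in\ell\Z$ for each $L$.

This is clear if $w(h)\in\Q$, so assume that $w(h)$ is irrational. Then distinct monomials in $h$ with coefficients in $k^*$ have distinct valuations as soon as their degrees differ, and the subfield $k(h)$ of $L$ has residue field $\F_q$. Its finite extension $k(C)$ therefore has finite residue field. In $L$ we have $T_0x_0=-(T_1x_1+\dots+T_nx_n)$, and Lemma \ref{generic} gives
\[\theta+w(x_0)=w(x_1,\dots,x_n).\]
The $x_i$ are not all zero, so both sides are finite. We have found a point $x\in X(L)$ with $\mu(x)=\theta$. Since $X$ has an $\ell$-gap, $L$ is not $\ell$-admissible, and Lemma \ref{norm} applies.
\end{proof}

\section{Cubic threefolds and the main theorem.}
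In this section and the next we take $0<\theta<\frac12$. A $k$-point is then inner exactly when it reduces to $(1:0:\dots:0)$ modulo $\pi$. We write
\[\nu=\nu_2=N_2(x_1,x_2)+\pi N_2(x_3,x_4).\]

\begin{thm}\label{main}
Let $H\in\mo[x_0,\dots,x_4]$ be a cubic form whose coefficient of $x_0^3$ is a unit. Let $X\subset\p^4_k$ be given by
\begin{equation}\label{cubic}
x_0\,\nu(x_1,x_2,x_3,x_4)+\pi^2H(x_0,\dots,x_4)=0.
\end{equation}
Then $X$ has a $2$-gap, an inner $k$-point $P$ and an outer $k$-point $Q$. The class $P-Q\in A_0(X)$ is non-zero in $\CH_0(X)/2$. In particular, over every non-archimedean local field there are smooth cubic threefolds with $A_0\neq0$ and with at least two $R$-equivalence classes.
\end{thm}
\begin{proof}
Let $L$ be $2$-admissible and let $x\in\p^4(L)$ satisfy $\mu(x)=\theta$. Scale so that $x_0=1$. All coordinates are then integral, and Lemma \ref{form} gives
\[w(x_0\nu(x))\leq2\theta+1<2\leq w(\pi^2H(x)).\]
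So $x\notin X(L)$, and $X$ has a $2$-gap.

On points $(1:\pi y_1:\pi y_2:0:0)$, equation (\ref{cubic}) divided by $\pi^2$ reduces modulo $\pi$ to $N_2(y_1,y_2)=c$ with $c\in\F_q^*$. This is a smooth affine conic with an $\F_q$-point, and Hensel's lemma gives $P$. On points $(x_0:1:0:0:0)$ the reduction of (\ref{cubic}) has the simple root $x_0=0$, which gives $Q$. By Theorem \ref{inv} we have $\varphi(P-Q)=1$.

The forms (\ref{cubic}) fill a non-empty $\pi$-adically open subset of the space of cubic forms. Such a subset is Zariski dense, so it contains smooth forms.
\end{proof}

\begin{coro}
Let $k$ be a $p$-adic field and let $X$ be a smooth threefold as in Theorem \ref{main}. Then the cycle class map $\CH_0(X)/2\to H^6_{\text{\'et}}(X,\Z/2)$ is not injective.
\end{coro}
\begin{proof}
By Poincar\'e duality and local Tate duality, the target is dual to $H^2_{\text{\'et}}(X,\Z/2)$. The pairing of a zero-cycle with a class in this group is the evaluation of its image in $\Br(X)$. Since $\Br(X)=\Br(k)$, every zero-cycle of degree $0$ has trivial cycle class. This applies to $P-Q$.
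\end{proof}

The next corollary uses a theorem of Harari (Section 5 in \cite{har}): over a number field, a smooth cubic hypersurface of dimension at least $3$ which contains a rational line satisfies weak approximation.

\begin{coro}
Let $E$ be a number field and let $s$ be a positive integer. There is a smooth cubic threefold $X$ over $E$ such that $A_0(X)$ surjects onto $(\Z/2)^s$ and $X(E)/R$ has at least $2^s$ elements.
\end{coro}
\begin{proof}
Take a set $S$ of $s$ finite places. For $v\in S$ let $\nu_v$ be the form $\nu$ over $E_v$. The cubic form $x_0\nu_v+\pi_v^2x_0^3$ vanishes on the line $x_0=x_1=x_2=0$. By weak approximation in the vector space of cubic forms vanishing on this line, there is a smooth one over $E$ which is congruent to $x_0\nu_v+\pi_v^2x_0^3$ modulo $\pi_v^3$ for all $v\in S$. Let $X$ be its zero locus. Theorem \ref{main} applies over each $E_v$ and gives a homomorphism $\CH_0(X)\to(\Z/2)^S$. The inner and the outer points form non-empty open subsets of $X(E_v)$. By Harari's theorem the induced map $X(E)\to(\Z/2)^S$ is surjective, and both claims follow.
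\end{proof}

\begin{rem}
Every quadratic form in five variables over $k$ is isotropic, so the construction stops at threefolds. We prove nothing here about cubics of dimension $4$ or more.
\end{rem}

\section{The case $p\neq2$.}
In this section $k$ is a finite extension of $\Q_p$ with $p$ odd. We take $N_2(y_1,y_2)=y_1^2-uy_2^2$ with $u$ a non-square unit. Let $G\in\mo[x_1,\dots,x_4]$ be a cubic form which vanishes when $x_1=x_2=0$ and when $x_3=x_4=0$. Let $X$ be given by
\begin{equation}\label{special}
x_0\big(\nu(x_1,\dots,x_4)-\pi^2x_0^2\big)+\pi^2G(x_1,\dots,x_4)=0.
\end{equation}
This is a special case of (\ref{cubic}). The threefold $X$ contains the lines
\[\Lambda_1=\{x_0=x_3=x_4=0\},\qquad\Lambda_2=\{x_0=x_1=x_2=0\},\]
the inner point $P=(1:\pi:0:0:0)$ and the outer point $Q=(0:1:0:0:0)\in\Lambda_1$. We write $\sim$ for rational equivalence.

\begin{lemma}\label{two}
Let $L$ be a finite extension of $k$. On $X_L$ the following hold.

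(1) The intersection of $X_L$ with any line of $\p^4_L$ has class $3Q$.

(2) $2A_0(X_L)=0$.

(3) Every $L$-point of $\Lambda_1\cup\Lambda_2$ is rationally equivalent to $Q$.
\end{lemma}
\begin{proof}
Intersection with the divisor $X_L$ is a homomorphism $\CH_1(\p^4_L)\to\CH_0(X_L)$. It sends a line contained in $X_L$ to three times a point of that line. Applying this to $\Lambda_1$ gives (1).

Let $A\in X(L)$. We claim that $2A\sim2Q$. This is clear if $A$ lies on an $L$-line of $X_L$ which meets $\Lambda_1$. Otherwise the plane spanned by $A$ and $\Lambda_1$ cuts $X_L$ in $\Lambda_1$ and a conic $D$ through $A$. Moreover $D$ is either smooth or a pair of conjugate lines meeting at $A$. In both cases some line of the plane cuts out $2A$ on $D$. So $2A\sim D\cdot\Lambda_1\sim2Q$. Applying the claim over the finite extensions of $L$ and pushing forward, we get (2).

For $A\in\Lambda_2(L)$ we now have both $3A\sim3Q$ and $2A\sim2Q$, which gives (3).
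\end{proof}

Let $L\langle t\rangle$ be the ring of power series over $L$ which converge on the closed unit disc, and let $\mo_L\langle t\rangle$ be its subring of series with integral coefficients. The next lemma is a standard form of rigidity.

\begin{lemma}\label{rigid}
Let $Y$ be an elliptic curve over a finite extension $L$ of $k$, and let $\psi:\Spec L\langle t\rangle\to Y$ be an $L$-morphism. Then $\psi(1)-\psi(0)\in2Y(L)$.
\end{lemma}
\begin{proof}
We may assume that $\psi(0)$ is the origin. Pull back multiplication by $2$ along $\psi$ to get a $Y[2]$-torsor over $L\langle t\rangle$. For every finite extension $M/L$, the ring $M\langle t\rangle$ is a principal ideal domain, and each of its units is a constant times a series which reduces to $1$. Such a series is a square because $p$ is odd. Thus $H^1(M\langle t\rangle,\Z/2)=M^*/M^{*2}$, and the torsor becomes trivial over $M\langle t\rangle$ for some finite Galois extension $M/L$. Since $Y[2](M\langle t\rangle)=Y[2](M)$, the torsor comes from $\Spec L$. It is trivial at $t=0$, so it is trivial at $t=1$.
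\end{proof}

\begin{lemma}\label{points}
Let $L/k$ be finite of odd degree and let $A\in X(L)$. On $X_L$ we have $A\sim Q$ if $A$ is outer, and $A\sim P$ if $A$ is inner.
\end{lemma}
\begin{proof}
\emph{Case 1.} $A$ is outer. Write $A=(a_0:a:a')$ with $a,a'\in L^2$ and $w(a,a')=0$. Then $w(a_0)>-\frac12$. Put $\alpha=N_2(a)$ and $\beta=\pi N_2(a')$. By Remark \ref{odd} and Lemma \ref{form}, $w(\alpha)\neq w(\beta)$ and the smaller of the two is at most $1$.

If $a=0$ or $a'=0$, then $G$ vanishes at $A$, and $a_0(\alpha+\beta-\pi^2a_0^2)=0$. As $w(\pi^2a_0^2)>1$, this forces $a_0=0$. So $A\in\Lambda_1\cup\Lambda_2$ and Lemma \ref{two} applies.

Assume now that $a,a'\neq0$. On the plane $\Pi=\{(x_0:sa:ta')\}$, equation (\ref{special}) reads
\[x_0(\alpha s^2+\beta t^2-\pi^2x_0^2)+\pi^2(\gamma s^2t+\delta st^2)=0,\]
with $\gamma,\delta\in\mo_L$. Suppose that $w(\alpha)<w(\beta)$. The other case is the same with the roles of $s$ and $t$ exchanged. Setting $s=1$ we obtain
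\begin{equation}\label{fix}
x_0=\frac{\pi^2}{\alpha}\Big(1+\frac\beta\alpha t^2\Big)^{-1}\big(x_0^3-\gamma t-\delta t^2\big).
\end{equation}
Since $w(\pi^2/\alpha)\geq1$, the right side is a contraction of $\mo_L\langle t\rangle$ in the variable $x_0$. Let $\xi(t)$ be its fixed point. For $t=0$ and for $t=1$, the value $\xi(t)$ is the only solution of (\ref{fix}) in $\mo_L$. In particular $\xi(0)=0$.

At $t=1$, any solution of (\ref{fix}) outside $\mo_L$ has valuation $-\frac12w(\pi^2/\alpha)\leq-\frac12$. So $a_0\in\mo_L$ and $\xi(1)=a_0$. We get a morphism
\[\psi=(\xi(t):a:ta'):\Spec L\langle t\rangle\to X_L\cap\Pi\]
with $\psi(0)\in\Lambda_1$ and $\psi(1)=A$.

The morphism $\psi$ dominates a component of the plane cubic $X_L\cap\Pi$, and it lifts to the normalization $Y$ of that component. The curve $Y$ has an $L$-point, so it is geometrically integral, and its genus is $0$ or $1$. In genus $0$ we have $A\sim\psi(0)$ at once. In genus $1$ the same conclusion follows from Lemma \ref{rigid} and Lemma \ref{two} (2). Finally $\psi(0)\sim Q$ by Lemma \ref{two} (3).

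\emph{Case 2.} $A$ is inner and $A\neq P$. Let $\varphi_L$ be the push-forward $\CH_0(X_L)\to\CH_0(X)$ followed by $\varphi$. Since $[L:k]$ is odd, $\varphi_L$ is $1$ on inner $L$-points and $0$ on outer ones. The line through $A$ and $P$ contains an outer $L$-point, namely its point with $x_0=0$. So it does not lie in $X_L$, and it cuts out a cycle $A+P+A'$ with $A'\in X(L)$. This cycle is equivalent to $3Q$, so $\varphi_L(A')=0$. By Case 1 we have $A'\sim Q$. Then $A+P\sim2Q\sim2P$, and $A\sim P$.
\end{proof}

\begin{thm}\label{exact}
For $X$ given by (\ref{special}), the group $A_0(X)$ has order $2$ and is generated by $P-Q$.
\end{thm}
\begin{proof}
Let $z$ be a zero-cycle of degree $0$. Choose a finite Galois extension $M/k$ over which its support consists of rational points. Let $L$ be the fixed field of a Sylow $2$-subgroup of $\operatorname{Gal}(M/k)$. Then $[L:k]$ is odd, and the residue field of every point of $z_L$ is reached from $L$ by a tower of quadratic extensions.

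Let $L''/L'$ be a step of such a tower. The push-forward to $X_{L'}$ of an $L''$-point is either twice an $L'$-point or a closed point of degree $2$. A point of degree $2$ spans an $L'$-line. If this line lies in $X$, the point is equivalent to twice an $L'$-point. If not, it is equivalent to $3Q$ minus an $L'$-point, by Lemma \ref{two} (1). Going down the towers, we see that $z_L$ is equivalent to an integral combination of $L$-points.

By Lemma \ref{points}, $z_L$ is a multiple of $P-Q$. The map $A_0(X)\to A_0(X_L)$ is injective, because $2A_0(X)=0$ and $[L:k]$ is odd. So $z$ is equivalent to $0$ or to $P-Q$. These two classes differ by Theorem \ref{main}.
\end{proof}

\begin{coro}\label{explicit}
Let $G_0=x_1^2x_3+x_3^2x_2+x_2^2x_4+x_4^2x_1$.

(1) Take $k=\Q_p$, $\pi=p$, $u\in\Z$ and $G=G_0$ in (\ref{special}). Then $X$ is smooth, and $A_0(X)\cong\Z/2$ is generated by $P-Q$.

(2) Over any finite extension of $\Q_p$, the same holds for $G=cG_0$, for all but finitely many $c\in\mo$.
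\end{coro}
\begin{proof}
Only smoothness remains to be checked. In (1) the equation has coefficients in $\Z$. Modulo $2$ its partial derivatives with respect to $x_1,x_2,x_3,x_4$ are $x_4^2,x_3^2,x_1^2,x_2^2$. Where these vanish, the derivative with respect to $x_0$ is $x_0^2$. So the threefold is smooth over $\F_2$, and therefore in characteristic $0$.

The same computation shows that $G_0-x_0^3$ is a smooth form. In (2), multiply $x_1,\dots,x_4$ by $c^{-1/3}$ over $\overline k$. The equation becomes $c^{-2/3}x_0\nu+\pi^2(G_0-x_0^3)=0$, which is smooth for all but finitely many $c$.
\end{proof}

\section{Other complete intersections.}
Let $k$ again be any non-archimedean local field. Put $P=(1:0:\dots:0)$ and $Q=(0:1:0:\dots:0)$. The first point is inner and the second is outer.

We will use the following remark twice. Among the systems of $r<n$ forms of given degrees vanishing at $P$ and $Q$, those which define a smooth complete intersection form a non-empty Zariski open set. Indeed, over $\overline k$ any two points of a smooth complete intersection can be moved to $P$ and $Q$. So every system over $\mo$ vanishing at $P$ and $Q$ is congruent, modulo any given power of $\pi$, to a smooth one vanishing at $P$ and $Q$.

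\begin{thm}
Let $r\geq2$ and $r<n\leq4r-3$. There is a smooth complete intersection $X$ of $r$ quadrics in $\p^n_k$ such that $A_0(X)$ surjects onto $\Z/2$. In particular this holds for two quadrics in $\p^5_k$.
\end{thm}
\begin{proof}
Take $\theta<\frac12$. Use the variables $x_0,x_1$ and $r-1$ blocks $z^{(2)},\dots,z^{(r)}$ of four variables. If $n<4r-3$, set the last $4r-3-n$ variables equal to $0$. Let $X$ be a smooth complete intersection through $P$ and $Q$ whose equations are congruent modulo $\pi^2$ to
\[x_0x_1,\quad\nu_2(z^{(2)}),\quad\dots,\quad\nu_2(z^{(r)}).\]
Let $x$ be a point of $\p^n$ over a $2$-admissible field with $x_0=1$ and $\mu(x)=\theta$. Either $w(x_1)=\theta$ or $w(z^{(i)})=\theta$ for some $i$. By Lemma \ref{form} one of the displayed forms has valuation at most $2\theta+1<2$ at $x$, so $x$ is not on $X$. Thus $X$ has a $2$-gap, and $\varphi(P-Q)=1$ by Theorem \ref{inv}.
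\end{proof}

\begin{thm}
Let $d\geq3$ and $n\geq2$. In each of the following cases there is a smooth hypersurface $X\subset\p^n_k$ of degree $d$ with the stated property.

(1) If $n\leq m^2$, where $1<m<d$ is a power of a prime $\ell$, then $A_0(X)$ surjects onto $\Z/\ell$.

(2) If $n\leq d^2-2m+1$, where $m\geq2$ divides $d$, then $X(k)/R$ has at least two elements. This covers $n\leq(d-1)^2$ for all $d$, and $n\leq d^2-3$ for even $d$.

(3) If $d$ is a power of $2$ and $n\leq d^2-3$, then $A_0(X)$ surjects onto $\Z/2$.
\end{thm}
\begin{proof}
Take $\theta<1/d$. In each case we give an integer $M$ and a form $F$ of degree $d$ over $\mo$, vanishing at $P$ and $Q$, with the following property: $w(F(x))<d$ for every point $x$ over an $M$-admissible field with $x_0=1$ and $\mu(x)=\theta$. Any smooth hypersurface through $P$ and $Q$ whose equation is congruent to $F$ modulo $\pi^d$ then has an $M$-gap. It is enough to treat the largest allowed $n$, since the property survives when the last variables are set equal to $0$.

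For (1) take $M=m$ and $F=x_0^{d-m}\nu_m(x_1,\dots,x_{m^2})$. Lemma \ref{form} gives $w(F(x))\leq m\theta+m-1<d$. An $m$-gap is the same as an $\ell$-gap, so Theorem \ref{inv} applies.

For (2) write $d=em$ and take $M=d(m-1)$. Divide $x_1,\dots,x_n$ into a first block $y$ of $(m-1)^2$ variables and blocks $z^{(2)},\dots,z^{(e^2)}$ of $m^2$ variables each. This uses $(m-1)^2+(e^2-1)m^2=d^2-2m+1$ variables. Put
\[F=\nu_e\big(x_0\nu_{m-1}(y),\ \nu_m(z^{(2)}),\ \dots,\ \nu_m(z^{(e^2)})\big).\]
At $x$ one of the blocks has valuation $\theta$. By Lemma \ref{form} the corresponding argument of $\nu_e$ has valuation at most $m\theta+m-1$. A second application of the lemma gives
\[w(F(x))\leq e(m\theta+m-1)+e-1=d\theta+d-1<d.\]
By Proposition \ref{req}, the points $P$ and $Q$ are not $R$-equivalent.

For (3) take $m=2$ in the construction for (2). Then $M=d$ is a power of $2$. So $X$ has a $2$-gap, and Theorem \ref{inv} applies.
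\end{proof}

\end{document}
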